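\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\us}{\underline{s}}
\newcommand{\os}{\overline{s}}

\begin{document}

\title{Estimating Average Treatment Effects Under Measurement Error in the Confounders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how accurately an average treatment effect can be estimated when the confounders are observed with classical measurement error. The $d$ confounders have an arbitrary density bounded away from zero and infinity on a cube. The propensity score and the outcome regressions are H\"older smooth of orders $\beta$ and $\gamma$. For ordinary smooth errors whose reciprocal characteristic function is a polynomial of degree $\alpha$, we find the minimax exponent for all $\beta,\gamma>0$; it has four regimes. In particular, the parametric rate is attainable if and only if $\min(\beta,\gamma)\ge\alpha$ and $\beta+\gamma\ge2\alpha+d/2$. For Gaussian errors the minimax rate is $(\log\log n/\log n)^{\beta+\gamma}$. Our estimators are built from a deconvolved residual-marked empirical process. They keep their rates when the error distribution is estimated from auxiliary measurements, and a multiplier bootstrap gives valid confidence intervals in the interior of the parametric regime.
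\end{abstract}

\section{Introduction}\label{sec.intro}

Cochran and Rubin (1973) pointed out half a century ago that adjusting for a fallible measurement of a confounder removes only part of the confounding bias. Test scores, blood pressure, dietary intake and reported income are all measurements of this kind. How accurately a treatment effect can be recovered from them is therefore a basic question for observational studies.

When the confounders are observed exactly, the theory is well developed. Let the propensity score and the outcome regression have smoothness $\beta$ and $\gamma$ in $d$ variables. Robins et al.\ (2008, 2009) showed that the threshold for the parametric rate is $\beta+\gamma=d/2$. Liu et al.\ (2017) attained that rate above the threshold without assuming a smooth covariate density, and Newey and Robins (2018) obtained fast remainders by estimating the two nuisance functions on separate samples. In the related problem of variance estimation, Aronow and Lopatto (2026) showed that a rough design can slow the minimax rate. These results all require the covariates themselves to be in the data.

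A second literature studies estimation under measurement error. Fan and Truong (1993) found the rates for nonparametric regression, and Butucea (2007) those for the integral of a squared density. Sufficient conditions for the parametric rate are available for average derivatives (Fan, 1995; Dong, Otsu and Taylor, 2021), partially linear models (Liang, 2000) and parametric regressions (Butucea and Taupin, 2008). Huang and Zhang (2023) treat a continuous treatment that is itself mismeasured.

Work on mismeasured confounders has concentrated on identification and on sufficient conditions. Kuroki and Pearl (2014) restore the effect by inverting the error mechanism. Battistin and Chesher (2014) approximate the bias for small error variances. McCaffrey, Lockwood and Setodji (2013) and Lockwood and McCaffrey (2016) construct corrected weights from a model for the propensity score. The proximal approach (Miao, Geng and Tchetgen Tchetgen, 2018; Cui et al., 2024) and the general theory of Bennett et al.\ (2023) give root-$n$ inference under conditions on bridge functions and on the rates at which these are estimated. To our knowledge, neither the minimax rate for the treatment effect nor the smoothness that root-$n$ estimation requires has been determined, even for one confounder with Laplace or normal error.

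This paper answers both questions. Our starting point is the idea behind the heteroskedasticity test of Song and Yuan (2026), which builds on Bierens (1982) and Dong and Taylor (2022). They multiply a residual by a weight in the latent regressor and deconvolve the product as a whole, so that the noise in the resulting process depends on the smoothness of that product. They then remove the effect of an estimated nuisance parameter by projection. Their nuisance parameters are finite dimensional. We apply the same two steps to the residuals that define the inverse propensity score and the outcome regression, with a family of weights that grows with the sample size.

Write $s=\beta+\gamma$, $\us=\min(\beta,\gamma)$ and $\os=\max(\beta,\gamma)$. For the ordinary smooth errors of order $\alpha$ that Song and Yuan consider, and their multivariate analogues, we prove that the minimax rate has exponent
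\begin{equation}\label{eq.rho}
\rho=\min\left\{\frac12,\ \frac{s}{2\alpha+2\os},\ \frac{2s}{2s+4\alpha+d},\ \frac{s}{2\alpha+d}\right\}.
\end{equation}
The rate is exactly $n^{-\rho}$ when $s>d/2$. When $s\le d/2$ our bounds agree up to a factor $e^{C\sqrt{\log n}}$, which we do not resolve. The second entry of \eqref{eq.rho} has no counterpart without measurement error: if one nuisance function has fewer than $\alpha$ derivatives, no finite smoothness of the other restores the parametric rate. For Gaussian errors we find the exact rate for all $\beta$ and $\gamma$.

Several tools come from earlier work. The separate samples for the two nuisance functions are those of Newey and Robins (2018), and our recursion is a sequential form of the series expansion in Liu et al.\ (2017). The lower bounds use paired sign perturbations as in Robins et al.\ (2009) and moment matching as in Lepski, Nemirovski and Spokoiny (1999). The scale $\log\log n/\log n$ is familiar from the deconvolution of compactly supported distributions (Meister, 2007; Wu and Yang, 2020).

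Section~\ref{sec.proc} constructs the estimators. Section~\ref{sec.theory} gives upper and lower bounds, first for ordinary smooth and then for supersmooth errors. Section~\ref{sec.unknown} allows an unknown error distribution, and Section~\ref{sec.boot} treats inference. Definitions and proofs are in the appendix.

\section{Estimation Procedure}\label{sec.proc}

Let $A\in\{0,1\}$ be a treatment, $Y(0)$ and $Y(1)$ the potential outcomes, and $Y=Y(A)$. The vector of confounders $X$ has density $f$ on $\X=[0,1]^d$ and is unobserved. We observe $(Y,A,W)$, where
\begin{equation}\label{eq.W}
W=X+\epsilon .
\end{equation}
Some coordinates of $\epsilon$ may be zero, so correctly measured confounders are allowed. The characteristic function $\phi(\xi)=\E e^{\ii\xi'\epsilon}$ is taken as known until Section~\ref{sec.unknown}. Put $\pi(x)=\Pr(A=1\mid X=x)$ and $m_t(x)=\E[Y\mid A=t,X=x]$. Under unconfoundedness the average treatment effect is
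\[
\tau=\E[Y(1)-Y(0)]=\E[m_1(X)]-\E[m_0(X)].
\]
We describe the estimation of $\psi=\E[m_1(X)]$. Replacing $A$ by $1-A$ gives the other term, and $\hat\tau$ is the difference of the two estimators.

Set $a=1/\pi$, $b=m_1$ and $q=f\pi$, so that $\psi=\int qab$. The functions $a$ and $b$ solve the conditional moment restrictions
\begin{equation}\label{eq.cmr}
\E[1-A\,a(X)\mid X]=0,\qquad \E[AY-A\,b(X)\mid X]=0 .
\end{equation}
For any bounded functions $\tilde a$ and $\tilde b$, these give the doubly robust identity of Robins, Rotnitzky and Zhao (1994),
\begin{equation}\label{eq.dr}
\E\big[\tilde b(X)+AY\tilde a(X)-A\,\tilde a(X)\tilde b(X)\big]=\psi-\int q(\tilde a-a)(\tilde b-b).
\end{equation}

Neither display can be used directly, because $X$ is latent. However, $e^{\ii\xi'W}/\phi(\xi)$ is conditionally unbiased for $e^{\ii\xi'X}$, and this correction extends to smooth functions by superposition. Consider first errors that are ordinary smooth of order $\alpha$. For $g$ in the Sobolev space $H^\alpha(\X)$, let $\bar g(x)=\int e^{\ii\xi'x}\check g(\xi)\,d\xi$ be its extension to $\R^d$ by the fixed linear operator of Appendix~\ref{app.def}. Define, in the $L^2$ sense,
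\begin{equation}\label{eq.K}
\K g(w)=\int e^{\ii\xi'w}\,\frac{\check g(\xi)}{\phi(\xi)}\,d\xi .
\end{equation}
For a mark $D\in\{1,A,AY\}$ and a set $I$ of observations, put
\[
\Lambda_I(D,g)=\frac1{|I|}\sum_{i\in I}D_i\,\K g(W_i).
\]
This is an unbiased estimator of $\E[Dg(X)]$. It acts entrywise on vectors and matrices of functions.

As weights we use the vector $B$ of normalized tensor-product B-splines with mesh $h$, where $1/h$ is an integer. For $D=1$ or $D=AY$, the deconvolved residual-marked process
\begin{equation}\label{eq.S}
S_I(D,\theta)=\Lambda_I(D,B)-\Lambda_I(A,BB'\theta)
\end{equation}
estimates $\E[\{D-A\,\theta'B(X)\}B(X)]$. The zero of this expectation gives the $L^2(q)$ projection of $a$, or of $b$, onto the splines.

We approach that zero with fresh data at each step, which avoids inverting a noisy Gram matrix. Split the sample into three groups whose sizes differ by at most one. Let $J=\lceil(\log n)^2\rceil$, and within a group take disjoint batches $I_1,\dots,I_J$ of sizes
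\[
n_j=\big\lfloor n/\{6(J-j+1)^2\}\big\rfloor .
\]
They fit into the group for large $n$. With $M$ the constant of Assumption~\ref{ass.P} below, iterate
\begin{equation}\label{eq.rec}
\theta_0=0,\qquad \theta_j=\theta_{j-1}+M^{-1}S_{I_j}(D,\theta_{j-1}),\quad j=1,\dots,J.
\end{equation}
Running \eqref{eq.rec} on the first group with $D=1$ gives $\hat a=\theta_J'B$. Running it on the second group with $D=AY$ gives $\hat b$. On the third group $I$ we compute
\begin{equation}\label{eq.psi}
\Lambda_I(1,\hat b)+\Lambda_I(AY,\hat a)-\Lambda_I(A,\hat a\hat b).
\end{equation}
The estimator $\hat\psi$ averages \eqref{eq.psi} over the three cyclic rotations of the groups, with weights $|I|/n$.

For errors $\epsilon\sim N(0,\Sigma)$ a simpler estimator suffices. Let $B$ be the orthonormal Legendre basis of the polynomials on $\X$ of degree at most $k$ in each variable. For a polynomial $g$, set $\K g=\exp(-\nabla'\Sigma\nabla/2)g$, a finite sum (Stefanski, 1989). With $I$ the whole sample, define
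\begin{equation}\label{eq.psiG}
\hat\psi=\Lambda_I(1,B)'\,\Lambda_I(A,BB')^{-1}\,\Lambda_I(AY,B),
\end{equation}
truncated to $[-M,M]$ and set to zero if the matrix is singular.

\section{Theoretical Results}\label{sec.theory}

We begin with the conditions common to both types of error. Fix $\beta,\gamma>0$ and $M\ge3$.

\begin{assumption}\label{ass.P}\quad
\begin{enumerate}[label=(\roman*)]
\item The observations $(Y_i,A_i,W_i)$, $i=1,\dots,n$, are i.i.d. The error $\epsilon$ is independent of $(X,A,Y(0),Y(1))$, and $A$ is independent of $(Y(0),Y(1))$ given $X$.
\item On $\X$ we have $M^{-1}\le f\le M$ and $M^{-1}\le\pi\le1-M^{-1}$. Also $\E[Y^2\mid X,A]\le M$.
\item $\|\pi\|_{C^\beta}\le M$ and $\|m_t\|_{C^\gamma}\le M$ for $t=0,1$.
\end{enumerate}
\end{assumption}

Part (i) combines classical measurement error with unconfoundedness given the true covariates. Part (ii) contains the usual overlap condition. The density $f$ need not even be continuous. For a given error distribution, let $\mathcal P$ be the class of laws satisfying Assumption~\ref{ass.P}, and define the minimax risk
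\[
\mathcal R_n=\inf_{\tilde\tau}\sup_{\mathcal P}\big\{\E(\tilde\tau-\tau)^2\big\}^{1/2}.
\]
Our estimators use $\beta$, $\gamma$ and $M$; we do not study adaptation. We first consider the ordinary smooth case.

\begin{assumption}\label{ass.O}
Let $\alpha\ge1$ be an integer.
\begin{enumerate}[label=(\roman*)]
\item $|\phi(\xi)|\ge c_\epsilon(1+|\xi|)^{-\alpha}$ for all $\xi\in\R^d$ and some $c_\epsilon>0$.
\item $1/\phi(\xi)=\sum_{|\nu|\le\alpha}c_\nu(\ii\xi)^\nu$ is a polynomial of degree exactly $\alpha$.
\end{enumerate}
\end{assumption}

Part (ii) implies part (i). It covers univariate and multivariate Laplace errors, gamma errors of integer shape, and independent sums or products of these laws. Under (ii), $\K g=\sum_\nu c_\nu\partial^\nu\bar g$. The upper bound needs only (i).

\begin{theorem}\label{thm.upper}
Suppose Assumptions \ref{ass.P} and \ref{ass.O}(i) hold, and $h^{-2\alpha-d}\le n/(\log n)^5$. Then, for large $n$,
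\begin{equation}\label{eq.risk}
\sup_{\mathcal P}\E(\hat\tau-\tau)^2\le C\left\{h^{2s}+\frac{h^{-2(\alpha-\us)_+}}{n}+\frac{h^{-4\alpha-d}}{n^2}\right\}.
\end{equation}
Take $1/h$ to be the integer part of $\min\{n^{\rho/s},(n/(\log n)^5)^{1/(2\alpha+d)}\}$. Then the root mean squared error is at most $Cn^{-\rho}$ if $s>d/2$, and at most $Cn^{-\rho}(\log n)^{5\rho}$ if $s\le d/2$.
\end{theorem}

The first term in \eqref{eq.risk} comes from the product of the two approximation errors. The second is the cost of deconvolving the rougher nuisance function. The third comes from the product of the two estimation errors. The condition on $h$ keeps the recursion stable. The next theorem shows that each of these four constraints reflects a real limit.

\begin{theorem}\label{thm.lower}
Suppose Assumptions \ref{ass.P} and \ref{ass.O}(ii) hold. Then, for large $n$,
\[
\mathcal R_n\ge c\max\Big\{n^{-1/2},\ n^{-\frac{s}{2\alpha+2\os}},\ n^{-\frac{2s}{2s+4\alpha+d}},\ n^{-\frac{s}{2\alpha+d}}e^{-C\sqrt{\log n}}\Big\}.
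\]
Consequently $\mathcal R_n=n^{-\rho+o(1)}$ for all $\beta,\gamma>0$, and $\mathcal R_n\asymp n^{-\rho}$ if $s>d/2$. Moreover, $\mathcal R_n=O(n^{-1/2})$ if and only if
\begin{equation}\label{eq.rootn}
\min(\beta,\gamma)\ge\alpha\quad\text{and}\quad\beta+\gamma\ge2\alpha+d/2 .
\end{equation}
\end{theorem}

The four regimes are as follows.
\[
\begin{array}{l|l}
\text{Region} & \rho\\ \hline
\us\ge\alpha,\quad s\ge2\alpha+d/2 & 1/2\\
\us<\alpha,\quad \os-\us\ge d/2 & s/(2\alpha+2\os)\\
d/2\le s<2\alpha+d/2,\quad \os-\us<d/2\quad & 2s/(2s+4\alpha+d)\\
s<d/2 & s/(2\alpha+d)
\end{array}
\]
For $\beta=\gamma$ the threshold is $\alpha+d/4$. The usual requirement that the product of two nuisance errors be $o(n^{-1/2})$, evaluated at the deconvolution rate $n^{-\beta/(2\beta+2\alpha+d)}$, would ask for $\beta>\alpha+d/2$. When also $d=1$, the third exponent equals that of Butucea (2007) for the integrated squared density. As an example, take one confounder with Laplace error, so that $\alpha=2$. If $\beta=\gamma=2$, the optimal rate is $n^{-8/17}$. If $\beta=2$ and $\gamma=5/2$, it is $n^{-1/2}$. If $\beta=1$ and $\gamma=10$, it is $n^{-11/24}$.

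We now turn to the supersmooth case.

\begin{assumption}\label{ass.S}
$\epsilon\sim N(0,\Sigma)$, where $\Sigma-\sigma^2e_1e_1'$ is positive semidefinite for some $\sigma>0$ and $e_1$ is the first coordinate vector.
\end{assumption}

This holds, for instance, if the first few confounders carry nondegenerate normal errors and the others are observed exactly.

\begin{theorem}\label{thm.gauss}
Suppose Assumptions \ref{ass.P} and \ref{ass.S} hold. Then, for all $\beta,\gamma>0$,
\[
\mathcal R_n\asymp\left(\frac{\log\log n}{\log n}\right)^{\beta+\gamma}.
\]
The estimator \eqref{eq.psiG} attains this rate with $k=\lfloor c_1\log n/\log\log n\rfloor$, for any small enough $c_1>0$.
\end{theorem}

Thus normal error in a single confounder rules out every polynomial rate, however small its variance and however large $\beta$ and $\gamma$ are.

\section{Case of Unknown Measurement Error}\label{sec.unknown}

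In practice the error distribution is usually learned from auxiliary data. We consider two sources. A \emph{repeated measurement} is $W^r=X+\epsilon^r$, observed for each unit, where $\epsilon^r$ has the law of $\epsilon$ and is independent of all other variables. An \emph{external sample} consists of $n$ independent draws $\epsilon_1^e,\dots,\epsilon_n^e$ from the law of $\epsilon$, independent of the main sample.

\begin{assumption}\label{ass.U}
One of the following holds.
\begin{enumerate}[label=(\roman*)]
\item A repeated measurement is available, Assumption \ref{ass.O}(ii) holds, and $\E\epsilon=0$. Only $\alpha$ and a bound on the $|c_\nu|$ are known.
\item An external sample is available and Assumption \ref{ass.O}(i) holds. Only $\alpha$ and $c_\epsilon$ are known.
\item A repeated measurement is available and Assumption \ref{ass.S} holds. Only a bound on the entries of $\Sigma$ is known.
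\end{enumerate}
\end{assumption}

In each case we modify $\Lambda_I$ using only the data indexed by $I$.

Under (i), the $c_\nu$ are Taylor coefficients of $\exp(-\log\phi)$, and hence polynomials in the cumulants of $\epsilon$ of orders $2$ to $\alpha$. Such a cumulant is the corresponding cumulant of $W$ minus that of $X$. The cumulant of $X$ is obtained by replacing one argument in the cumulant of $W$ by the same coordinate of $W^r$. So each $c_\nu$ is a polynomial in the moments of $(W,W^r)$. We insert sample moments, truncate at the known bound to get $\hat c_\nu$, and replace $\K g$ by $\sum_\nu\hat c_\nu\partial^\nu\bar g$.

Under (ii), no functional form is imposed on the error law. Let $\hat\phi$ be the empirical characteristic function of $\{\epsilon^e_i\}_{i\in I}$ and let $\underline\phi(\xi)=c_\epsilon(1+|\xi|)^{-\alpha}$. In the manner of Neumann (1997), we replace $1/\phi$ in \eqref{eq.K} by
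\[
\hat\chi=\hat\phi^{-1}\,1\{|\hat\phi|\ge\underline\phi/2\}.
\]

Under (iii), we replace $\Sigma$ by $\hat\Sigma=(2n)^{-1}\sum_i(W_i-W_i^r)(W_i-W_i^r)'$, with its entries truncated at the known bound.

\begin{theorem}\label{thm.unknown}
Suppose Assumption \ref{ass.P} holds. Under Assumption \ref{ass.U}(i) or (ii), the modified estimator satisfies the bounds of Theorem \ref{thm.upper}. Under Assumption \ref{ass.U}(iii), it attains the rate of Theorem \ref{thm.gauss}.
\end{theorem}

An external sample carries no information beyond the error law, so Theorem~\ref{thm.lower} applies to that design whenever Assumption~\ref{ass.O}(ii) holds. A repeated measurement also carries information about $X$, and we claim only the upper bounds for it.

\section{Multiplier Bootstrap}\label{sec.boot}

Return to a known ordinary smooth error, and suppose that both inequalities in \eqref{eq.rootn} are strict. Let $\varphi$ be
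\[
\K b(W)+AY\,\K a(W)-A\,\K(ab)(W)
\]
minus its analogue for the control arm. Then $\E\varphi=\tau$ and $v^2=\operatorname{Var}(\varphi)<\infty$. Let $\hat\varphi_i$ be the same expression for observation $i$, with the nuisance estimates from the rotation in which $i$ belongs to the third group. By construction $\hat\tau=n^{-1}\sum_i\hat\varphi_i$.

Because \eqref{eq.dr} has no first-order term, the nuisance functions need not be re-estimated when resampling. Let $\eta_1,\dots,\eta_n$ be i.i.d.\ multipliers with mean zero and variance one, independent of the data, and set
\[
T_n^*=n^{-1/2}\sum_{i=1}^n\eta_i(\hat\varphi_i-\hat\tau).
\]

\begin{theorem}\label{thm.boot}
Suppose Assumptions \ref{ass.P} and \ref{ass.O}(i) hold, with $\us>\alpha$ and $s>2\alpha+d/2$. Choose $h$ so that $nh^{2s}\to0$ and $nh^{4\alpha+d}\to\infty$. Then
\[
\sqrt n(\hat\tau-\tau)=n^{-1/2}\sum_{i=1}^n(\varphi_i-\tau)+o_p(1)\Longrightarrow N(0,v^2).
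\]
Conditionally on the data, $T_n^*$ converges weakly in probability to the same limit.
\end{theorem}

If $v>0$ and $z^*$ is a conditional quantile of $|T_n^*|$, the interval $\hat\tau\pm z^*/\sqrt n$ therefore has the corresponding asymptotic coverage. The variance $v^2$ can depend on the extension operator, and we do not claim that it is the smallest possible.

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt\parsep=1pt}
\item Aronow, P. M. and Lopatto, P. (2026). Nearly-minimax variance estimation under rough random design. arXiv:2607.13170.
\item Battistin, E. and Chesher, A. (2014). Treatment effect estimation with covariate measurement error. \emph{J. Econometrics} 178.
\item Bennett, A., Kallus, N., Mao, X., Newey, W., Syrgkanis, V. and Uehara, M. (2023). Source condition double robust inference on functionals of inverse problems. arXiv:2307.13793.
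\item Bierens, H. J. (1982). Consistent model specification tests. \emph{J. Econometrics} 20.
\item Butucea, C. (2007). Goodness-of-fit testing and quadratic functional estimation from indirect observations. \emph{Ann. Statist.} 35.
\item Butucea, C. and Taupin, M.-L. (2008). New $M$-estimators in semi-parametric regression with errors in variables. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 44.
\item Cochran, W. G. and Rubin, D. B. (1973). Controlling bias in observational studies: a review. \emph{Sankhy\=a A} 35.
\item Cui, Y., Pu, H., Shi, X., Miao, W. and Tchetgen Tchetgen, E. (2024). Semiparametric proximal causal inference. \emph{J. Amer. Statist. Assoc.} 119.
\item Demko, S., Moss, W. F. and Smith, P. W. (1984). Decay rates for inverses of band matrices. \emph{Math. Comp.} 43.
\item Dong, H., Otsu, T. and Taylor, L. (2021). Average derivative estimation under measurement error. \emph{Econometric Theory} 37.
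\item Dong, H. and Taylor, L. (2022). Nonparametric significance testing in measurement error models. \emph{Econometric Theory} 38.
\item Fan, J. and Truong, Y. K. (1993). Nonparametric regression with errors in variables. \emph{Ann. Statist.} 21.
\item Fan, Y. (1995). Average derivative estimation with errors-in-variables. \emph{J. Nonparametr. Stat.} 4.
\item Huang, W. and Zhang, Z. (2023). Nonparametric estimation of the continuous treatment effect with measurement error. \emph{J. R. Stat. Soc. B} 85.
\item Kuroki, M. and Pearl, J. (2014). Measurement bias and effect restoration in causal inference. \emph{Biometrika} 101.
\item Lepski, O., Nemirovski, A. and Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. \emph{Probab. Theory Related Fields} 113.
\item Liang, H. (2000). Asymptotic normality of parametric part in partially linear models with measurement error in the nonparametric part. \emph{J. Statist. Plann. Inference} 86.
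\item Liu, L., Mukherjee, R., Newey, W. K. and Robins, J. M. (2017). Semiparametric efficient empirical higher order influence function estimators. arXiv:1705.07577.
\item Lockwood, J. R. and McCaffrey, D. F. (2016). Matching and weighting with functions of error-prone covariates for causal inference. \emph{J. Amer. Statist. Assoc.} 111.
\item McCaffrey, D. F., Lockwood, J. R. and Setodji, C. M. (2013). Inverse probability weighting with error-prone covariates. \emph{Biometrika} 100.
\item Meister, A. (2007). Deconvolving compactly supported densities. \emph{Math. Methods Statist.} 16.
\item Miao, W., Geng, Z. and Tchetgen Tchetgen, E. (2018). Identifying causal effects with proxy variables of an unmeasured confounder. \emph{Biometrika} 105.
\item Neumann, M. H. (1997). On the effect of estimating the error density in nonparametric deconvolution. \emph{J. Nonparametr. Stat.} 7.
\item Newey, W. K. and Robins, J. M. (2018). Cross-fitting and fast remainder rates for semiparametric estimation. arXiv:1801.09138.
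\item Robins, J., Li, L., Tchetgen Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. \emph{IMS Collections} 2.
\item Robins, J., Rotnitzky, A. and Zhao, L. P. (1994). Estimation of regression coefficients when some regressors are not always observed. \emph{J. Amer. Statist. Assoc.} 89.
\item Robins, J., Tchetgen Tchetgen, E., Li, L. and van der Vaart, A. (2009). Semiparametric minimax rates. \emph{Electron. J. Stat.} 3.
\item Schumaker, L. L. (2007). \emph{Spline Functions: Basic Theory}, 3rd ed. Cambridge University Press.
\item Song, X. and Yuan, J. (2026). Testing heteroskedasticity under measurement error. arXiv preprint.
\item Stefanski, L. A. (1989). Unbiased estimation of a nonlinear function of a normal mean with application to measurement error models. \emph{Comm. Statist. Theory Methods} 18.
\item Stein, E. M. (1970). \emph{Singular Integrals and Differentiability Properties of Functions}. Princeton University Press.
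\item van der Vaart, A. W. and Wellner, J. A. (1996). \emph{Weak Convergence and Empirical Processes}. Springer.
\item Wu, Y. and Yang, P. (2020). Optimal estimation of Gaussian mixtures via denoised method of moments. \emph{Ann. Statist.} 48.
\end{list}}

\appendix

\section{Some Definitions}\label{app.def}

Positive constants $c$ and $C$ may change from line to line. They depend only on $d,\beta,\gamma,M$, the error distribution, and the fixed choices made below. We write $|\cdot|$ for the Euclidean norm and $|\cdot|_\infty$ for the maximum norm. For a random vector $\zeta$, let
\[
\|\zeta\|_*=\sup_{|u|\le1}\{\E(u'\zeta)^2\}^{1/2}.
\]
This satisfies the triangle inequality, and $\|R\zeta\|_*\le\|R\|\,\|\zeta\|_*$ for a nonrandom matrix $R$ with spectral norm $\|R\|$.

For $t>0$ and $j=\lceil t\rceil-1$, the norm $\|g\|_{C^t}$ is the largest sup norm of the derivatives of order at most $j$, plus the largest H\"older constant of exponent $t-j$ of the derivatives of order $j$. The Sobolev norm is $\|g\|_{H^\alpha}^2=\sum_{|\nu|\le\alpha}\int_\X(\partial^\nu g)^2$. There is a bounded linear extension operator $g\mapsto\bar g$ from $H^\alpha(\X)$ to $H^\alpha(\R^d)$ (Stein, 1970, Chapter VI), and we fix one.

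Fix an integer $r\ge\max(\alpha+2,\os)$. The entries $B_l$ of $B$ are $h^{-d/2}$ times the tensor-product B-splines of order $r$ on the grid $h\mathbb Z^d$, restricted to $\X$ and indexed by $l\in\mathbb Z^d$. We keep the at most $Ch^{-d}$ of them that do not vanish on $\X$. We use three standard facts (Schumaker, 2007, Chapters 4, 6 and 12).
\begin{enumerate}[label=(S\arabic*)]
\item $B_l\ge0$, $\sum_lB_l=h^{-d/2}$, $\int B_l\le h^{d/2}$, and $B_lB_{l'}=0$ if $|l-l'|_\infty\ge r$. Also $c|u|\le\|u'B\|_2\le|u|$. In particular $|B(x)|^2\le h^{-d}$ and $\|u'B\|_\infty\le h^{-d/2}|u|_\infty$.
\item If $0<t\le r$, every $g\in C^t$ is within $Ch^t\|g\|_{C^t}$ of a spline in the sup norm.
\item If $g$ is a linear combination of splines and of products of two splines, then $\|g\|_{H^\alpha}\le Ch^{-\alpha}\|g\|_2$.
\end{enumerate}
Fact (S3) holds because such a $g$ is $\alpha$ times continuously differentiable and is a polynomial of bounded degree on each grid cell.

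Let $G=\int qBB'=\E[A\,B(X)B(X)']$, and let $g_h$ denote the $L^2(q)$ projection of $g$ onto the splines. Since $M^{-2}\le q\le M$, the eigenvalues of $G$ lie in $[c,M]$.

Finally, $\mathrm{TV}$ is the total variation distance and $d_H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$. We have $\mathrm{TV}\le d_H$, both $\mathrm{TV}$ and $d_H^2$ are subadditive over products, and
\begin{equation}\label{eq.tri}
d_H^2(P,Q)\le\int\frac{(dP-dQ)^2}{dP+dQ}\le2d_H^2(P,Q).
\end{equation}
Let $\Pi_g$ be the law of a Poisson process with finite intensity $g$. The formula $\E\prod_i\ell(O_i)=\exp\int(\ell-1)g$, for a product over its points $O_i$, gives
\begin{equation}\label{eq.poi}
d_H^2(\Pi_{g_1},\Pi_{g_2})\le\int(\sqrt{g_1}-\sqrt{g_2})^2,\qquad
\int\frac{d\Pi_{g_1}\,d\Pi_{g_2}}{d\Pi_g}=\exp\int\frac{(g_1-g)(g_2-g)}{g}.
\end{equation}

\section{Proofs of Theorems}\label{app.thm}

\begin{proof}[Proof of Theorem \ref{thm.upper}]
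By the triangle inequality it suffices to treat one arm and one rotation. Write $\hat a-a_h=e_a'B$ and $\hat b-b_h=e_b'B$. The vectors $e_a$ and $e_b$ are independent. Put $\kappa=h^{-2\alpha-d}/n\le1$. Lemma~\ref{lem.rec} and (S1) give
\begin{equation}\label{eq.e}
\|e_a\|_*^2\le\frac{Ch^{-2\alpha}}{n},\qquad \E|e_a|^2\le C\kappa,\qquad\sup_x\E\{\hat a(x)-a_h(x)\}^2\le C\kappa,
\end{equation}
and the same bounds hold for $b$.

The functions $a_h-a$ and $b_h-b$ are orthogonal to the splines in $L^2(q)$, so
\[
\int q(\hat a-a)(\hat b-b)=\int q(a_h-a)(b_h-b)+e_a'Ge_b .
\]
The first term is at most $Ch^s$ in absolute value by Lemma~\ref{lem.proj}, because $\|a\|_{C^\beta}\le C$. Conditioning on $e_b$ gives $\E(e_a'Ge_b)^2\le M^2\|e_a\|_*^2\,\E|e_b|^2$. Hence
\begin{equation}\label{eq.rem}
\E\Big\{\int q(\hat a-a)(\hat b-b)\Big\}^2\le C\big(h^{2s}+h^{-4\alpha-d}/n^2\big).
\end{equation}

Next, $\hat a\hat b-a_hb_h=(\hat a-a_h)\hat b+a_h(\hat b-b_h)$. By independence, \eqref{eq.e} and the boundedness of $a_h$ and $b_h$, its second moment is at most $C\kappa$ at every $x$. So (S3) yields
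\begin{equation}\label{eq.sob}
\E\|\hat a-a_h\|_{H^\alpha}^2+\E\|\hat b-b_h\|_{H^\alpha}^2+\E\|\hat a\hat b-a_hb_h\|_{H^\alpha}^2\le Ch^{-4\alpha-d}/n .
\end{equation}
Lemma~\ref{lem.proj}, the Leibniz rule and $(j-\us)_++(l-\us)_+\le(j+l-\us)_+$ give
\begin{equation}\label{eq.sob2}
\|a_h\|_{H^\alpha}+\|b_h\|_{H^\alpha}+\|a_hb_h\|_{H^\alpha}\le Ch^{-(\alpha-\us)_+}.
\end{equation}

Now condition on the first two groups. By \eqref{eq.key} in Lemma~\ref{lem.K}, the statistic \eqref{eq.psi} differs from the left side of \eqref{eq.dr}, evaluated at $(\hat a,\hat b)$, by an error whose mean square is at most
\[
Cn^{-1}\big(\|\hat a\|_{H^\alpha}^2+\|\hat b\|_{H^\alpha}^2+\|\hat a\hat b\|_{H^\alpha}^2\big).
\]
Together with \eqref{eq.rem}--\eqref{eq.sob2}, this proves \eqref{eq.risk}.

For the stated $h$ we have $h\ge n^{-\rho/s}$. The first three entries of \eqref{eq.rho} give
\[
\rho\le\tfrac12,\qquad(\rho/s)(\alpha+\os)\le\tfrac12,\qquad(\rho/s)(s+2\alpha+d/2)\le1 .
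\]
So the last two terms of \eqref{eq.risk} are at most $n^{-2\rho}$. If $s>d/2$, the third inequality implies $(\rho/s)(2\alpha+d)<1$, and then $h^s\asymp n^{-\rho}$. If $s\le d/2$, then $\rho=s/(2\alpha+d)$ and $h^s\asymp n^{-\rho}(\log n)^{5\rho}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.lower}]
We construct one submodel and apply Lemma~\ref{lem.test} four times.

\emph{The submodel.} Let $P_\epsilon$ be the law of $\epsilon$ and $L=\sum_\nu c_\nu(-\partial)^\nu$. Taking Fourier transforms shows that $LP_\epsilon=\delta_0$ as distributions. This has two consequences. First, $(Lg)*P_\epsilon=g$ for every $g\in C_c^\infty$. Second, $0$ lies in the support of $P_\epsilon$. Hence $f_0=1_\X*P_\epsilon$ satisfies
\[
f_0\ge\Pr(|\epsilon|_\infty\le1/4)>0\quad\text{on }Q=[1/4,3/4]^d .
\]

Fix a nonzero $\Psi\in C_c^\infty((0,1)^d)$ with $\int\Psi=0$, and for small $h>0$ put
\[
H=\sum_\nu c_\nu h^{\alpha-|\nu|}(-\partial)^\nu\Psi .
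\]
Then $\int H=0$, and each derivative of $H$ is bounded uniformly in $h$. As $h\to0$, $H$ converges uniformly to $\sum_{|\nu|=\alpha}c_\nu(-\partial)^\nu\Psi$. This limit is nonzero, because its Fourier transform is the product of two nonzero entire functions. After rescaling $\Psi$, we may assume $|H|\le1$ and $\int H^2\ge c$.

Choose $N\asymp h^{-d}$ disjoint cells $x_j+(0,h)^d$ in $Q$. Let $H_j=H((\cdot-x_j)/h)$ and $\Psi_j=\Psi((\cdot-x_j)/h)$. Then $H_j=h^\alpha L\Psi_j$, so $H_j*P_\epsilon=h^\alpha\Psi_j$. For $|u_j|\le1/2$ and $|v_j|,|z_j|\le c_0$, put $U=\sum_ju_jH_j$, $V=\sum_jv_jH_j$, $Z=\sum_jz_jH_j$ and
\begin{equation}\label{eq.sub}
q=\frac{1+U}{2},\qquad a=2+\frac{h^\beta V}{1+U},\qquad b=\frac12+\frac{h^\gamma Z}{1+U}.
\end{equation}
Let $X$ have density $f=qa=1+U+h^\beta V/2$, which integrates to one. Given $X$, let $A$ and $Y(1)$ be independent Bernoulli variables with means $1/a(X)$ and $b(X)$, and let $Y(0)=0$. On cell $j$, the function $a-2$ is $h^\beta v_j$ times a rescaling of $H/(1+u_jH)$, which has compact support and uniformly bounded derivatives. Thus $\|a-2\|_{C^\beta}\le Cc_0$, and likewise $\|b-1/2\|_{C^\gamma}\le Cc_0$. For a small fixed $c_0$, all these laws belong to $\mathcal P$.

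Since $\int H=0$,
\begin{equation}\label{eq.tau}
\tau=\int qab=\frac12+\frac{h^{s+d}}{2}\sum_{j=1}^Nv_jz_jF(u_j),\qquad F(u)=\int\frac{H^2}{1+uH}.
\end{equation}
The events $\{A=0\}$, $\{A=1,Y=1\}$ and $\{A=1,Y=0\}$ have subdensities $q(a-1)$, $qb$ and $q(1-b)$ in $X$. Their subdensities in $W$ are therefore
\begin{equation}\label{eq.obs}
p_0=\frac{f_0}{2}+\frac{h^\alpha}{2}\sum_j(u_j+h^\beta v_j)\Psi_j,\qquad
p_\pm=\frac{f_0}{4}+\frac{h^\alpha}{4}\sum_j(u_j\pm2h^\gamma z_j)\Psi_j .
\end{equation}
For small $h$, all three are at least $c$ on $Q$. In the Poisson sample of Lemma~\ref{lem.test}, the three events give independent processes with intensities $2np_0$, $2np_+$ and $2np_-$. Their restrictions to different cells are independent. The restriction to cell $j$ depends only on $(u_j,v_j,z_j)$, and the part outside the cells does not depend on the parameters.

\emph{First bound.} Take $U=V=Z=0$, and compare this law with the one in which $b=1/2+cn^{-1/2}$. By \eqref{eq.poi}, $d_H\le1/2$ for small $c$, while $\tau$ changes by $cn^{-1/2}$.

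\emph{Second bound.} Take all $u_j=0$. If $\beta\le\gamma$, fix all $v_j=c_0$ and compare $z_j\equiv0$ with $z_j\equiv c_0$. If $\beta>\gamma$, exchange the roles of $v$ and $z$. By \eqref{eq.poi} and \eqref{eq.obs}, $d_H^2\le Cnh^{2\alpha+2\os}$. By \eqref{eq.tau}, the two values of $\tau$ differ by at least $ch^s$. Take $h$ to be a small multiple of $n^{-1/(2\alpha+2\os)}$.

\emph{Third bound.} Take all $u_j=0$, and let $\sigma_j$ be independent uniform signs. The first prior sets $v_j=z_j=c_0\sigma_j$, and the second sets $v_j=-z_j=c_0\sigma_j$. Under each prior $\tau$ is constant, and the two values differ by at least $ch^s$.

Fix a cell. Let $P_\pm$ be the law of its untreated points when $v_j=\pm c_0$, and $P'_\pm$ the law of its treated points when $z_j=\pm c_0$. The two mixtures on this cell are
\[
Q_0=\tfrac12(P_+\otimes P'_++P_-\otimes P'_-),\qquad Q_1=\tfrac12(P_+\otimes P'_-+P_-\otimes P'_+).
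\]
Both their difference and their sum factorize:
\[
Q_0-Q_1=\tfrac12(P_+-P_-)\otimes(P'_+-P'_-),\qquad Q_0+Q_1=\tfrac12(P_++P_-)\otimes(P'_++P'_-).
\]
By \eqref{eq.tri}, \eqref{eq.poi} and \eqref{eq.obs},
\[
d_H^2(Q_0,Q_1)\le2\,d_H^2(P_+,P_-)\,d_H^2(P'_+,P'_-)\le C\,(nh^{2\alpha+2\beta+d})(nh^{2\alpha+2\gamma+d}).
\]
Summing over cells gives $Cn^2h^{2s+4\alpha+d}$. Take $h$ to be a small multiple of $n^{-2/(2s+4\alpha+d)}$.

\emph{Fourth bound.} Fix all $v_j=z_j=c_0$. Let $k$ be the smallest even integer with $k\ge\sqrt{\log n}$. For $t=0,1$, let $\mu_t$ put mass $2^{1-k}\binom kl$ at $l/(2k)$ for each $l\in\{0,\dots,k\}$ of the same parity as $t$. Prior $t$ draws the $u_j$ independently from $\mu_t$.

Integration against $\mu_0-\mu_1$ is $2^{1-k}$ times a $k$th finite difference with step $1/(2k)$. So $\mu_0$ and $\mu_1$ have the same moments of orders below $k$. Moreover, for some $\bar u\in[0,1/2]$,
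\[
\int F\,d(\mu_0-\mu_1)=2^{1-k}(2k)^{-k}F^{(k)}(\bar u)=2^{1-k}(2k)^{-k}\,k!\int\frac{H^{k+2}}{(1+\bar uH)^{k+1}}\ge e^{-Ck}.
\]
The inequality uses that $k$ is even, that $k!\ge(k/e)^k$, and that $\int H^{k+2}\ge(\int H^2)^{k/2+1}$. By \eqref{eq.tau}, the prior means of $\tau$ differ by at least $\delta=ch^se^{-Ck}$. The prior standard deviations are at most $Ch^{s+d/2}$.

On cell $j$ the intensity has the form $g+u_j\Delta$, with $\lambda_j=\int\Delta^2/g\le C_2nh^{2\alpha+d}$ for a constant $C_2$. Choose $h$ so that this bound equals $\lambda=e^{-4\sqrt{\log n}}$. Then $h^{d/2}e^{Ck}\to0$, so the prior standard deviations are $o(\delta)$. Also $N\le n$ for large $n$. By \eqref{eq.poi}, the two mixtures $Q_0$ and $Q_1$ on the cell satisfy
\[
\int\frac{(dQ_0-dQ_1)^2}{d\Pi_g}=\sum_{l\ge k}\frac{\lambda_j^l}{l!}\Big\{\int u^l\,d(\mu_0-\mu_1)\Big\}^2\le\lambda^k\le n^{-4}.
\]
By the Cauchy--Schwarz inequality, $\mathrm{TV}(Q_0,Q_1)\le n^{-2}$, and the sum over cells is at most $1/n$. Lemma~\ref{lem.test} gives $\mathcal R_n\ge c\delta\ge cn^{-s/(2\alpha+d)}e^{-C\sqrt{\log n}}$.

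\emph{Consequences.} If $s>d/2$, the fourth entry of \eqref{eq.rho} exceeds the third, so the first three bounds match Theorem~\ref{thm.upper}. If $s\le d/2$, the fourth bound matches it up to $n^{o(1)}$. Finally, $\rho=1/2$ is equivalent to \eqref{eq.rootn}, which implies $s>d/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.gauss}]
\emph{Upper bound.} For a polynomial $g$ we have $\E g(x+\epsilon)=\exp(\nabla'\Sigma\nabla/2)g(x)$. Hence $\Lambda_I(D,g)$ is unbiased for $\E[Dg(X)]$.

Let $\|g\|_\#$ be the sum of the absolute values of the monomial coefficients of $g$. Each entry $g$ of $B$ or $BB'$ has total degree at most $2kd$ and $\|g\|_\#\le C^k$. On polynomials of this degree, a second derivative multiplies $\|\cdot\|_\#$ by at most $(2kd)^2$. The series for $\K g$ has at most $kd+1$ terms, so $\|\K g\|_\#\le e^{Ck\log k}$. The moments of the normal law give $\E[D^2(1+|W|)^{4kd}]\le e^{Ck\log k}$.

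Let $E_n$ be the sum of the absolute errors of all entries of the three factors in \eqref{eq.psiG}, before inversion. There are at most $Ck^{2d}$ entries, so for small $c_1$,
\begin{equation}\label{eq.En}
\E E_n\le e^{Ck\log k}n^{-1/2}\le n^{-1/4}.
\end{equation}
Thus $E_n\le n^{-1/8}$ with probability at least $1-n^{-1/8}$.

The population matrix $\int qBB'$ has eigenvalues at least $M^{-2}$. The two population vectors have norm at most $C$, by Bessel's inequality. On the event $E_n\le n^{-1/8}$, the untruncated estimator is therefore within $Cn^{-1/8}$ of its population version $\int qa_kb_k$. Here $a_k$ and $b_k$ are the $L^2(q)$ projections of $a$ and $b$ onto the span of $B$. By Jackson's theorem, a function in $C^t$ is uniformly within $Ck^{-t}\|g\|_{C^t}$ of that span. So
\[
\Big|\psi-\int qa_kb_k\Big|=\Big|\int q(a-a_k)(b-b_k)\Big|\le Ck^{-s}.
\]
Since $|\psi|\le M$, truncation gives a mean squared error of at most $C(k^{-2s}+n^{-1/8})$.

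\emph{Lower bound.} Now let $k=\lceil7\log n/\log\log n\rceil$ and $l=\lceil\os\rceil+1$. With $y=2x_1-1$, define on $\X$
\[
H(x)=(1-y^2)^{l-1/2}\cos\{(k+2l)\arccos y\}.
\]
Then $|H|\le1$. The cosine is the Chebyshev polynomial of degree $k+2l$. It is orthogonal, with weight $(1-y^2)^{-1/2}$, to $(1-y^2)^l$ times any polynomial of degree below $k$. Hence $\int x_1^jH=0$ for $j<k$.

By the chain rule, the $j$th derivative of the cosine in $y$ is at most $Ck^j(1-y^2)^{-j}$ in absolute value. So the derivatives of $H$ of order $j\le\lceil\os\rceil$ are bounded by $Ck^j$, and interpolation gives $\|H\|_{C^t}\le Ck^t$ for $t\le\os$. Substituting $y=\cos\vartheta$ and using the Riemann--Lebesgue lemma shows that $\int H^2\ge c$ for large $k$.

Define two laws from $(q,a,b)$ as in the preceding proof, using
\[
\big(\tfrac12,\ 2,\ \tfrac12\big)\qquad\text{and}\qquad\big(\tfrac12,\ 2+c_0k^{-\beta}H,\ \tfrac12+c_0k^{-\gamma}H\big).
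\]
Both belong to $\mathcal P$ for small $c_0$. Their values of $\tau$ differ by $\frac12c_0^2k^{-s}\int H^2\ge ck^{-s}$. Their three latent subdensities differ by bounded multiples of $H$.

By Assumption~\ref{ass.S}, $\epsilon$ has the law of $\sigma\zeta e_1$ plus an independent vector, with $\zeta$ standard normal. Further convolution does not increase an $L^1$ norm. So the total variation distance for one observation is at most $C\|H*n_\sigma\|_{L^1(\R)}$, where $n_\sigma$ is the $N(0,\sigma^2)$ density and $H$ is viewed as a function of $x_1$, extended by zero. In terms of Hermite polynomials,
\[
n_\sigma(w-x)=n_\sigma(w)\sum_{j\ge0}\mathrm{He}_j(w/\sigma)\frac{(x/\sigma)^j}{j!},\qquad\E|\mathrm{He}_j(\zeta)|\le\sqrt{j!}.
\]
Therefore, for large $n$,
\[
\|H*n_\sigma\|_1\le\sum_{j\ge k}\frac{\sigma^{-j}}{\sqrt{j!}}\le e^{-(k\log k)/3}\le n^{-2}.
\]
The distance between the two Poisson samples is at most $2n$ times the distance for one observation, so it tends to zero. Lemma~\ref{lem.test} completes the proof.
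\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.unknown}]
The proofs of Theorem~\ref{thm.upper} and Lemma~\ref{lem.rec} use three properties of $\Lambda_I$: linearity in $g$, independence across disjoint index sets, and the bound \eqref{eq.key}. They do not use unbiasedness. The first two properties hold by construction, so in cases (i) and (ii) we need only verify \eqref{eq.key}.

In case (i), $\phi$ is infinitely differentiable, so $\epsilon$ has moments of all orders. By Chebyshev's inequality, the sample moments are within distance one of their means except with probability $C/|I|$. On that neighbourhood the polynomial giving $c_\nu$ is Lipschitz. Since $\hat c_\nu$ is bounded, $\E(\hat c_\nu-c_\nu)^2\le C/|I|$. Let $Z_\nu=D\,\partial^\nu\bar g(W)$, with average $\bar Z_\nu$ over $I$. As in Lemma~\ref{lem.K}, $\E Z_\nu^2\le C\|g\|_{H^\alpha}^2$. The error of the modified $\Lambda_I(D,g)$ is
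\[
\sum_\nu\hat c_\nu(\bar Z_\nu-\E Z_\nu)+\sum_\nu(\hat c_\nu-c_\nu)\E Z_\nu ,
\]
and \eqref{eq.key} follows.

In case (ii) we have
\[
|\hat\chi|\le2/\underline\phi,\qquad|\phi\hat\chi-1|\le2|\hat\phi-\phi|/\underline\phi .
\]
The second bound is immediate when $|\hat\phi|\ge\underline\phi/2$. Otherwise its left side is one and $|\hat\phi-\phi|\ge\underline\phi/2$. Condition on the external sample. By the first bound and the argument of Lemma~\ref{lem.K}, the variance is at most $C\|g\|_{H^\alpha}^2/|I|$. By the Cauchy--Schwarz inequality and Plancherel's theorem, the squared bias is at most $C\int|\phi\hat\chi-1|^2|\check g|^2$. Since $\E|\hat\phi-\phi|^2\le1/|I|$, its expectation is at most $C\|g\|_{H^\alpha}^2/|I|$.

In case (iii), consider an entry $g$ of $B$ or $BB'$. The finite series for $\K g$ shows that replacing $\Sigma$ by $\hat\Sigma$ changes $\K g$ by at most $e^{Ck\log k}\|\hat\Sigma-\Sigma\|$ in the norm $\|\cdot\|_\#$. So $\Lambda_I(D,g)$ changes by at most this amount times $n^{-1}\sum_i|D_i|(1+|W_i|)^{2kd}$. Because $\E\|\hat\Sigma-\Sigma\|^2\le C/n$, the Cauchy--Schwarz inequality shows that \eqref{eq.En} still holds, with a larger $C$. The rest of that proof is unchanged.
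\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.boot}]
For large $n$ we have $h^{-2\alpha-d}\le nh^{2\alpha}\le n^{1-\alpha/s}$, so \eqref{eq.rem} and \eqref{eq.sob} apply. Fix one arm and one rotation, and let $i$ belong to the third group. By Lemma~\ref{lem.K}, \eqref{eq.sob} and the last part of Lemma~\ref{lem.proj}, the contribution of this arm to $\hat\varphi_i-\varphi_i$ has second moment at most
\[
C\,\E\big(\|\hat a-a\|_{H^\alpha}^2+\|\hat b-b\|_{H^\alpha}^2+\|\hat a\hat b-ab\|_{H^\alpha}^2\big)\le C\big(h^{2(\us-\alpha)}+h^{-4\alpha-d}/n\big)\to0 .
\]
Given the first two groups, these contributions are i.i.d. By \eqref{eq.dr} their conditional mean is $-\int q(\hat a-a)(\hat b-b)$, which is $o_p(n^{-1/2})$ by \eqref{eq.rem}. Chebyshev's inequality, summed over arms and rotations, gives $n^{-1/2}\sum_i(\hat\varphi_i-\varphi_i)=o_p(1)$. The central limit theorem proves the first claim.

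Conditionally on the data, $T_n^*-n^{-1/2}\sum_i\eta_i(\varphi_i-\tau)$ has mean zero and variance at most
\[
\frac2n\sum_i(\hat\varphi_i-\varphi_i)^2+2(\hat\tau-\tau)^2=o_p(1).
\]
For i.i.d.\ centred square-integrable summands, the multiplier sum $n^{-1/2}\sum_i\eta_i(\varphi_i-\tau)$ converges conditionally to $N(0,v^2)$ almost surely (van der Vaart and Wellner, 1996, Lemma 2.9.5). This proves the second claim.
\end{proof}

\section{Lemmas and Proofs}\label{app.lem}

\begin{lemma}\label{lem.K}
Suppose Assumptions \ref{ass.P} and \ref{ass.O}(i) hold. For $D\in\{1,A,AY\}$ and $g\in H^\alpha(\X)$, we have $\E[D\,\K g(W)]=\E[Dg(X)]$ and $\E[D^2\,\K g(W)^2]\le C\|g\|_{H^\alpha}^2$. Hence
\begin{equation}\label{eq.key}
\E\big\{\Lambda_I(D,g)-\E[Dg(X)]\big\}^2\le C\|g\|_{H^\alpha}^2/|I| .
\end{equation}
\end{lemma}

\begin{proof}
Plancherel's theorem gives $\|\K g\|_{L^2(\R^d)}\le C\|\bar g\|_{H^\alpha(\R^d)}\le C\|g\|_{H^\alpha}$. The error $\epsilon$ is independent of $(X,D)$, and $\E[D^2\mid X]$ and $f$ are at most $M$. So
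\[
\E[D^2\,\K g(W)^2]\le M^2\,\E\int\K g(x+\epsilon)^2\,dx=M^2\|\K g\|_{L^2(\R^d)}^2 .
\]
Averaging over $\epsilon$ multiplies the integrand in \eqref{eq.K} by $\phi(\xi)$. Thus $\E\,\K g(x+\epsilon)=\bar g(x)$ for almost every $x$, which gives the identity for the mean.
\end{proof}

\begin{lemma}\label{lem.proj}
Suppose Assumption \ref{ass.P} holds, and let $R=\mathrm{Id}-G/M$. There is a constant $\omega<1$ such that $\|R\|\le\omega$ and, for all $u$ and $j\ge0$,
\begin{equation}\label{eq.band}
|R^ju|_\infty\le(2rj+1)^{d/2}\omega^j|u|_\infty .
\end{equation}
Let $0<t\le r$ and $\|g\|_{C^t}\le C$, and write $g_h=\theta'B$. Then $|\theta|_\infty\le Ch^{d/2}$, $\|g_h-g\|_\infty\le Ch^t$, and
\[
\|\partial^\nu g_h\|_\infty\le Ch^{-(|\nu|-t)_+}\quad\text{for }|\nu|\le\alpha .
\]
If $t>\alpha$, then also $\|\partial^\nu(g_h-g)\|_\infty\le Ch^{t-\alpha}$ for $|\nu|\le\alpha$.
\end{lemma}

\begin{proof}
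The bound on $\|R\|$ follows from the eigenvalue bounds for $G$. For \eqref{eq.band} we argue as in Demko, Moss and Smith (1984). By (S1), a row of $R^j$ has at most $(2rj+1)^d$ nonzero entries, and its Euclidean norm is at most $\omega^j$. The Cauchy--Schwarz inequality gives \eqref{eq.band}.

Since $G^{-1}=M^{-1}\sum_{j\ge0}R^j$, it follows that $|G^{-1}u|_\infty\le C|u|_\infty$. Now $\theta=G^{-1}\int qgB$, so $|\theta|_\infty\le Ch^{d/2}\|g\|_\infty$ and $\|g_h\|_\infty\le C\|g\|_\infty$. Applying the last inequality to $g$ minus the spline in (S2) gives $\|g_h-g\|_\infty\le Ch^t$.

On a grid cell, let $P$ be the Taylor polynomial of $g$ of degree $\lceil t\rceil-1$ at the centre. Then $g_h-P$ is a polynomial of bounded degree, and it is at most $Ch^t$ in absolute value on the cell. Rescaling the cell gives $|\partial^\nu(g_h-P)|\le Ch^{t-|\nu|}$. The two derivative bounds follow, because $|\partial^\nu P|\le C$ for all $\nu$, and $|\partial^\nu(g-P)|\le Ch^{t-|\nu|}$ for $|\nu|<t$.
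\end{proof}

\begin{lemma}\label{lem.rec}
Suppose the conditions of Theorem \ref{thm.upper} hold. Let $\theta^*$ be the coefficient vector of $a_h$ if $D=1$, and that of $b_h$ if $D=AY$. Then, for large $n$, the recursion \eqref{eq.rec} satisfies
\[
\|\theta_J-\theta^*\|_*\le Ch^{-\alpha}n^{-1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq.cmr}, $\E[DB(X)]=G\theta^*$. Put $\zeta_j=S_{I_j}(D,\theta_{j-1})-G(\theta^*-\theta_{j-1})$. Then $\theta_j-\theta^*=R(\theta_{j-1}-\theta^*)+M^{-1}\zeta_j$, and so
\[
\theta_j=(\theta^*-R^j\theta^*)+\varepsilon_j,\qquad\varepsilon_j=M^{-1}\sum_{l=1}^jR^{j-l}\zeta_l .
\]
By Lemma~\ref{lem.proj} and (S1), the spline with coefficients $\theta^*-R^j\theta^*$ is bounded by $C$, uniformly in $j$. Since $|B(x)|^2\le h^{-d}$,
\begin{equation}\label{eq.loc}
\sup_x\E\{\theta_j'B(x)\}^2\le C\big(1+h^{-d}\|\varepsilon_j\|_*^2\big).
\end{equation}

The batch $I_j$ is independent of $\theta_{j-1}$. For $|u|\le1$, apply \eqref{eq.key} and (S3) to the functions $u'B$ and $(u'B)(\theta_{j-1}'B)$. This gives
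\[
\E[(u'\zeta_j)^2\mid\theta_{j-1}]\le\frac{Ch^{-2\alpha}}{n_j}\int(u'B)^2\big\{1+(\theta_{j-1}'B)^2\big\}.
\]
Taking expectations and using \eqref{eq.loc}, we obtain a constant $C_1$ such that
\begin{equation}\label{eq.zeta}
\|\zeta_j\|_*\le C_1h^{-\alpha}n_j^{-1/2}\big(1+h^{-d/2}\|\varepsilon_{j-1}\|_*\big).
\end{equation}

For large $n$ we have $n_l^{-1/2}\le4(J-l+1)n^{-1/2}$ for all $l$. We show by induction that $h^{-d/2}\|\varepsilon_j\|_*\le1$ for all $j\le J$. This is true for $j=0$. If it is true for all indices below $j$, then \eqref{eq.zeta} gives
\begin{equation}\label{eq.ind}
\|\varepsilon_j\|_*\le8C_1h^{-\alpha}n^{-1/2}\sum_{l=1}^j\omega^{j-l}(J-l+1).
\end{equation}
The sum is at most $J/(1-\omega)$. The condition on $h$ then gives
\[
h^{-d/2}\|\varepsilon_j\|_*\le\frac{8C_1J}{(1-\omega)(\log n)^{5/2}}\le1
\]
for large $n$, which completes the induction.

At $j=J$, the sum in \eqref{eq.ind} is at most $(1-\omega)^{-2}$. Finally, $|R^J\theta^*|\le C\omega^J\le n^{-1/2}$ for large $n$.
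\end{proof}

\begin{lemma}\label{lem.test}
Consider two priors on $\mathcal P$, which may depend on $n$. Let $\mathbb Q_0$ and $\mathbb Q_1$ be the corresponding mixture laws of a sample whose size is Poisson with mean $2n$. Suppose that $\mathrm{TV}(\mathbb Q_0,\mathbb Q_1)\le1/2$. Suppose also that there are numbers $\tau_0,\tau_1$ with $|\tau_0-\tau_1|\ge\delta$ such that, under prior $t$, $|\tau-\tau_t|\le\delta/4$ with probability tending to one. Then $\mathcal R_n\ge\delta/10$ for large $n$.
\end{lemma}

\begin{proof}
Let $\tilde\tau$ be an estimator based on $n$ observations, and let $p=\sup_{\mathcal P}\Pr(|\tilde\tau-\tau|\ge\delta/4)$. With probability tending to one, the Poisson sample has at least $n$ points. Apply $\tilde\tau$ to $n$ of them, chosen and ordered at random, and select the nearer of $\tau_0$ and $\tau_1$. The two error probabilities of this test sum to at most $2p+o(1)$. They also sum to at least $1-\mathrm{TV}(\mathbb Q_0,\mathbb Q_1)\ge1/2$. Hence $p\ge1/5$ for large $n$, and the maximal mean squared error is at least $\delta^2/80$.
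\end{proof}

\end{document}
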